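\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Stable solutions to the Allen-Cahn equation]{Rotational symmetry of stable solutions to the Allen-Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $u$ be a stable entire solution of the Allen-Cahn equation which is asymptotic to $C_{p,q} \times \R^k$, where $C_{p,q}$ is the minimal cone over $S^p \times S^q$, $p,q \geq 2$, and $p+q \geq 6$. We show that $u$ is invariant under $O(p+1) \times O(q+1)$. In particular, every counterexample to De Giorgi's conjecture in $\R^9$ which is modelled on the Simons cone is a function of three variables. We also show that the minimizers asymptotic to $C_{p,q}$ form a totally ordered family.
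\end{abstract}
\maketitle

\section{Introduction}

Entire solutions of the Allen-Cahn equation
\begin{equation}
\label{ac}
\Delta u = W'(u), \qquad W(u) = \tfrac{1}{4} \, (1-u^2)^2, \qquad u: \R^N \to (-1,1),
\end{equation}
describe phase transitions, and at large scales their level sets resemble minimal hypersurfaces. Three classes of solutions have received particular attention. A solution is stable if $\int |\nabla \zeta|^2 + W''(u) \, \zeta^2 \geq 0$ for all compactly supported $\zeta$. It is a minimizer if no compactly supported perturbation lowers the energy $\int \frac{1}{2} |\nabla u|^2 + W(u)$. It is monotone if $\partial_N u > 0$. Minimizers and monotone solutions are stable.

The basic example is the planar solution given by the profile $g(\xi) = \tanh(\xi/\sqrt{2})$. De Giorgi conjectured that every monotone solution is planar if $N \leq 8$. This was proved in \cite{GG} for $N=2$ and in \cite{AC} for $N=3$. Savin \cite{Savin} proved it for $N \leq 8$ under the condition
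\begin{equation}
\label{limits}
\lim_{X_N \to \pm\infty} u = \pm 1.
\end{equation}
The recent preprint \cite{OpenAI} removes this condition, and shows that non-constant stable solutions are planar for $N \leq 7$. These dimensions are sharp. Del Pino, Kowalczyk, and Wei \cite{dPKW} found non-planar monotone solutions in $\R^9$, modelled on the minimal graph of Bombieri, De Giorgi, and Giusti \cite{BDG}. In $\R^8$, there are the saddle solution of Cabr\'e and Terra \cite{CT}, the stable solutions of Pacard and Wei \cite{PW}, and the minimizers of Liu, Wang, and Wei \cite{LWW}. The examples modelled on the Simons cone are invariant under $O(4) \times O(4)$ by construction. The question arises whether this symmetry is forced by the behavior at infinity. We show that it is.

Throughout, we fix integers $p,q \geq 2$ with $p+q \geq 6$ and an integer $k \geq 0$, and we put $n = p+q+2$ and $N = n+k$. Points of $\R^N$ are written as $X = (x,y)$, where $x = (x',x'') \in \R^{p+1} \times \R^{q+1}$ and $y \in \R^k$. Let $s = |x'|$, $t = |x''|$, and
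\[C_{p,q} = \{x \in \R^n: q \, s^2 = p \, t^2\}, \qquad \bC = C_{p,q} \times \R^k.\]
The Simons cone is $C_{3,3}$. Given a solution $u$, we put $u_R(X) = u(RX)$ and
\[\mu_R = \frac{1}{\sigma} \, \Big ( \frac{1}{2R} \, |\nabla u_R|^2 + R \, W(u_R) \Big ) \, dX, \qquad \sigma = \int_{-1}^1 \sqrt{2W}.\]
A cone is called a \textit{blow-down} of $u$ if $\mu_{R_m}$ converges to its area measure, with multiplicity one, for some sequence $R_m \to \infty$. For a minimizer, this amounts to saying that $u_{R_m}$ converges in $L_{loc}^1$ to $1$ on one side of the cone and to $-1$ on the other \cite{Modica1}.

\begin{theorem}
\label{main.theorem}
Let $u$ be a stable solution of (\ref{ac}). Suppose that every sequence $R_m \to \infty$ has a subsequence along which $u$ blows down to a rotated copy of $\bC$. Then, after a rigid motion and possibly a change of sign, the following holds:
\begin{itemize}
\item[(i)] The function $u$ depends only on $s$, $t$, and $y$.
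\item[(ii)] As $R \to \infty$, we have $\mu_R \to \mathcal{H}^{N-1}|_{\bC}$, and $u_R \to \text{\rm sign}(q s^2 - p t^2)$ away from $\bC$.
\item[(iii)] We have $\partial_s u > 0$ for $s > 0$ and $\partial_t u < 0$ for $t > 0$.
\end{itemize}
\end{theorem}

A solution satisfying (i)--(iii) is said to be in \textit{standard position}. In the two cases of greatest interest, it is enough to know a single blow-down.

\begin{theorem}
\label{monotone.theorem}
Let $u$ be a monotone solution on $\R^{n+1}$ which satisfies (\ref{limits}). If some blow-down of $u$ is congruent to $C_{p,q} \times \R$, then $u$ is a function of $s$, $t$, and $X_{n+1}$ after a rigid motion of the first $n$ variables.
\end{theorem}

\begin{theorem}
\label{ordering.theorem}
Let $u$ be a stable solution on $\R^n$ which has $C_{p,q}$ as a blow-down. Then $u$ can be put in standard position. If $u_1$ and $u_2$ are minimizers on $\R^n$ in standard position, then $u_1 < u_2$, $u_1 \equiv u_2$, or $u_1 > u_2$. In particular, such a minimizer is determined by the number $u(0)$.
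\end{theorem}

\begin{corollary}
\label{simons}
Let $p=q$, and let $u$ be a minimizer on $\R^n$ which has $C_{p,p}$ as a blow-down. After a rigid motion, either $u$ is the saddle solution, or $u$ has no zeros on $C_{p,p}$.
\end{corollary}

For minimal hypersurfaces asymptotic to $C_{p,q}$, symmetry is a theorem of Simon and Solomon \cite{SS}; see also \cite{Mazet}. For the Allen-Cahn equation, the closest results known to us are the following. Cabr\'e \cite{Cabre} proved that the saddle solution is unique among functions of $s$ and $t$ which vanish on $C_{p,p}$ and have the sign of $s-t$. Lee and Sarnataro \cite{LS} recently proved that a minimizer asymptotic to $C_{p,p}$ is the saddle solution, provided that the leading asymptotic coefficient of its nodal set vanishes. Our results require no condition on that coefficient and no rate of convergence. Moreover, Theorem \ref{main.theorem} covers solutions which are merely stable, and cones with a singular axis of any dimension.

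Some questions remain. We do not show that every value of $u(0)$ occurs in Theorem \ref{ordering.theorem}, nor that a minimizer is determined by its asymptotic coefficient; thus \cite{LS} is not a special case. We do not classify the symmetric solutions in Theorem \ref{monotone.theorem}. Finally, the assumption on the blow-down is needed in our proof even for $n=8$, where $C_{3,3}$ and $C_{2,4}$ are the only non-flat minimizing cones known to us.

Our strategy comes from Brendle's proof of the uniqueness of the Bryant soliton \cite{Brendle1}. There, one differentiates the solution along approximate Killing fields to obtain a solution of the linearized equation. Its distance from the explicit solutions is measured at each scale, and a blow-down to a cylinder shows that this distance must vanish. The steps are as follows.

In Section \ref{asymptotics}, we describe the transition layer near the regular part of $\bC$. Nothing is assumed or proved about its shape near the axis $\{x=0\}$.

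In Section \ref{angular}, we consider the derivatives $K_a u$, where $K_a$ runs through the generators of $G = SO(p+1) \times SO(q+1)$. We show that $\sum_a (K_a u)^2$ satisfies a Hardy inequality, and so cannot concentrate near the axis. This estimate takes over the role which the Anderson-Chow inequality plays in \cite{Brendle1}.

In Section \ref{linearized}, we blow down the functions $K_a u$ and obtain Jacobi fields on $\bC$. The commutation relations of the $K_a$ pass to the limit. They imply that all terms of degree at most one can be removed by moving $\bC$.

In Section \ref{proof.of.main}, we deduce that the deviation from symmetry at least doubles when the scale increases by a fixed factor. Since it tends to zero at infinity, it vanishes. Theorems \ref{monotone.theorem} and \ref{ordering.theorem} are proved in Sections \ref{one.blow.down} and \ref{ordering}.

Several other ideas are borrowed. The readjustment of the rotation fields at each scale follows the neck improvement theorems in \cite{BC} and \cite{Brendle2}. The use of Hardy-type bounds near a singular axis goes back to Simon \cite{Simon1}. The estimate in Section \ref{angular} is an angular version of the inequality of Sternberg and Zumbrun \cite{SZ}. Division by a positive derivative of $u$ is the device of \cite{BCN}, \cite{GG}, and \cite{AC}. Limits of the linearized Allen-Cahn operator were analyzed in \cite{CM}. The comparison of two minimizers through their maximum and minimum is classical; see e.g. \cite{Moser}.

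\section{The asymptotic geometry of the transition layer}

\label{asymptotics}

Let $b_0 = \frac{9}{10}$, so that $W''(\lambda) \geq 1$ for $|\lambda| \geq b_0$. Comparison with a radial solution shows that
\begin{equation}
\label{exponential}
f(X) \leq C \, e^{-\frac{d}{2}} \sup_{B_d(X)} f \qquad \text{if $f \geq 0$ and $\Delta f \geq f$ weakly in $B_d(X)$.}
\end{equation}

We say that $u_m: \R^N \to (-1,1)$ is an \textit{approximating sequence} if $\eps_m^2 \, \Delta u_m = W'(u_m)$, $\eps_m \to 0$, and
\[\Big ( \frac{\eps_m}{2} \, |\nabla u_m|^2 + \frac{1}{\eps_m} \, W(u_m) \Big ) \, dX \to \sigma \, \mathcal{H}^{N-1}|_{\bC}.\]
Modica's inequality \cite{Modica2} gives
\begin{equation}
\label{modica}
\eps_m \, |\nabla u_m| \leq \sqrt{2 \, W(u_m)} = \tfrac{1}{\sqrt{2}} \, (1-u_m^2).
\end{equation}

\begin{proposition}[cf. \cite{HT}, \cite{Wang}]
\label{layer}
Let $u_m$ be an approximating sequence. After passing to a subsequence, there is a continuous unit normal $\nu$ on $\bC \setminus \{x=0\}$ with the following properties:
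\begin{itemize}
\item[(i)] We have $\eps_m \, |\nabla u_m|^2 \, dX \to \sigma \, \mathcal{H}^{N-1}|_{\bC}$. Moreover, $u_m \to 1$ locally uniformly on the side of $\bC$ into which $\nu$ points, and $u_m \to -1$ locally uniformly on the other side.
\item[(ii)] If $X_m \to X \in \bC \setminus \{x=0\}$ and $\sup_m |u_m(X_m)| < 1$, then a subsequence of $u_m(X_m + \eps_m \, \cdot)$ converges in $C_{loc}^\infty$ to $g(\langle \cdot,\nu(X) \rangle + a)$ for some $a \in \R$.
\end{itemize}
\end{proposition}

\textbf{Proof.}
Hutchinson and Tonegawa \cite{HT} proved the first statement in (i). They also showed that, for each $b \in (0,1)$, the sets $\{|u_m| \leq b\}$ converge locally to $\bC$ in the Hausdorff sense.

We next use two results of K.~Wang \cite{Wang}. First, suppose that $|u_m| \leq b$ at the center of a ball on which the energy ratio is sufficiently close to that of a hyperplane, and that $\eps_m$ is small relative to the radius. Then the level set through the center is, in a smaller cylinder, a graph with a uniform $C^{1,\alpha}$ bound. Second, a non-constant entire solution whose energy ratios are at most slightly larger than that of a hyperplane is planar.

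The first result applies near each regular point of $\bC$. It shows that the level sets converge to $\bC$ in $C^1$. The second result and the monotonicity formula \cite{Modica3} show that the limit in (ii) is planar, and its level sets are then parallel to $T_X \bC$. In particular, $u_m$ changes sign across the single sheet $\{u_m=0\}$. This determines $\nu$ and completes the proof. \\

\begin{lemma}
\label{tail}
Suppose that $\eps_m^2 \, \Delta \varphi = W''(u_m) \, \varphi$ on the support of a cutoff function $\eta$. For $b \in [b_0,1)$, we have
\[\int_{\{|u_m| \geq b\}} \eta^2 \, \varphi^2 \leq C \, (1-b^2)^{\frac{1}{2}} \int \eta^2 \, \varphi^2 + C \, \eps_m^2 \int |\nabla \eta|^2 \, \varphi^2,\]
where $C$ is a numerical constant.
\end{lemma}

\textbf{Proof.}
Let $\Lambda = \min \{(1-u_m^2)^{-\frac{1}{4}},(1-b^2)^{-\frac{1}{4}}\}$. By (\ref{modica}), we have $\eps_m^2 \, |\nabla \Lambda|^2 \leq \frac{1}{8} \Lambda^2$. Testing the equation with $\eta^2 \Lambda^2 \varphi$ gives
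\[\int W''(u_m) \, \eta^2 \Lambda^2 \varphi^2 \leq \eps_m^2 \int |\nabla(\eta \Lambda)|^2 \, \varphi^2 \leq \int \Big ( \frac{1}{4} \, \eta^2 + 2 \eps_m^2 \, |\nabla \eta|^2 \Big ) \, \Lambda^2 \varphi^2.\]
On $\{|u_m| \geq b_0\}$ we have $W''(u_m) \geq 1$, and on the complement $\Lambda$ is bounded. We obtain the assertion upon multiplying by $(1-b^2)^{\frac{1}{2}}$. \\

\begin{corollary}
\label{vector.fields}
For every continuous vector field $Y$ on $\R^N$ and every $\rho > 0$,
\[\eps_m \int_{B_\rho} \langle Y,\nabla u_m \rangle^2 \to \sigma \int_{\bC \cap B_\rho} \langle Y,\nu \rangle^2.\]
\end{corollary}

\textbf{Proof.}
By Proposition \ref{layer}(i), a thin neighborhood of the axis contributes arbitrarily little. The same is true of $\{|u_m| \geq b\}$ for $b$ close to $1$, by Lemma \ref{tail} applied to the partial derivatives of $u_m$. On the remaining set, $\nabla u_m/|\nabla u_m|$ converges uniformly to $\nu$ by Proposition \ref{layer}(ii). \\

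\section{A Hardy inequality for the angular derivatives}

\label{angular}

Let $\{K_a\}$ be the collection of the vector fields $x_i \, \partial_j - x_j \, \partial_i$, $i < j$, where $x_i$ and $x_j$ are both coordinates of $x'$ or both coordinates of $x''$. They form a basis of the Lie algebra $\mathfrak{g}$ of $G$, which is semisimple since $p,q \geq 2$. We write
\[S(u) = \sum_a (K_a u)^2.\]
If $u$ solves (\ref{ac}), then each function $\varphi = K_a u$ solves $\Delta \varphi = W''(u) \, \varphi$.

\begin{lemma}
\label{kato}
Let $u$ be a stable solution. Let $\Psi$ be a locally Lipschitz vector-valued function which satisfies $\Delta \Psi = W''(u) \, \Psi$ on the open set $\{\Psi \neq 0\}$. Then, for every compactly supported Lipschitz function $\eta$,
\begin{align}
\int |\nabla(\eta \Psi)|^2 + W''(u) \, \eta^2 \, |\Psi|^2 &= \int |\Psi|^2 \, |\nabla \eta|^2, \label{tested} \\
\int_{\{\Psi \neq 0\}} \eta^2 \, |\Psi|^2 \, \Big | \nabla \frac{\Psi}{|\Psi|} \Big |^2 &\leq \int |\Psi|^2 \, |\nabla \eta|^2. \label{gain}
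\end{align}
\end{lemma}

\textbf{Proof.}
To obtain (\ref{tested}), we test the equation with $\eta^2 \, (|\Psi|-\delta)^+ \, \Psi/|\Psi|$ and let $\delta \to 0$. We then subtract the stability inequality for the function $\eta \, |\Psi|$. The difference $|\nabla(\eta \Psi)|^2 - |\nabla(\eta \, |\Psi|)|^2$ is the integrand on the left hand side of (\ref{gain}). \\

\begin{proposition}
\label{hardy}
If $u$ is a stable solution, then
\[\int \frac{\eta^2}{|x|^2} \, S(u) \leq \int |\nabla \eta|^2 \, S(u)\]
for every compactly supported Lipschitz function $\eta$.
\end{proposition}

\textbf{Proof.}
Consider the bivector $\Psi = x' \wedge \nabla_{x'} u$. Its components are the functions $K_a u$ belonging to the first factor of $G$. Where $\Psi \neq 0$, we can write $\Psi/|\Psi| = \omega \wedge \tau$, where $\omega = x'/s$ and $\tau \in \R^{p+1}$ is a unit vector orthogonal to $\omega$. If $e \in \R^{p+1}$ is a unit vector orthogonal to $\omega$ and $\tau$, then
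\[\partial_e(\omega \wedge \tau) = \frac{1}{s} \, e \wedge \tau + \omega \wedge \partial_e \tau.\]
The two terms on the right are orthogonal, and the first has length $\frac{1}{s}$. There are $p-1$ orthonormal choices for $e$. Therefore,
\[\Big | \nabla \frac{\Psi}{|\Psi|} \Big |^2 \geq \frac{p-1}{s^2} \geq \frac{1}{|x|^2}.\]
We insert this into (\ref{gain}), and add the corresponding inequality for $x''$. \\

Proposition \ref{hardy} is invariant under scaling, so it holds for each member of a stable approximating sequence.

\section{Analysis of the linearized equation}

\label{linearized}

In this section, $u_m$ is an approximating sequence as in Proposition \ref{layer}. A Jacobi field is a solution of $\Delta_{\bC} \psi + |A_{\bC}|^2 \, \psi = 0$ on an open subset of $\bC \setminus \{x=0\}$.

\begin{proposition}
\label{compactness}
Let $B$ be an open ball. Suppose that $\eps_m^2 \, \Delta \varphi_m = W''(u_m) \, \varphi_m$ in $B$, and that $\eps_m \int_B \varphi_m^2$ is bounded. After passing to a subsequence, there is a Jacobi field $\psi$ on $(\bC \cap B) \setminus \{x=0\}$ such that
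\begin{equation}
\label{strong}
\eps_m \int_E (\varphi_m - \psi \, |\nabla u_m|)^2 \to 0
\end{equation}
for every compact set $E \subset B \setminus \{x=0\}$. Here, $\psi$ is extended continuously to $B \setminus \{x=0\}$.
\end{proposition}

\textbf{Proof.}
Away from $\bC$, the assertion follows from Proposition \ref{layer}(i) and Lemma \ref{tail}. It therefore suffices to work near a regular point $X_0 \in \bC \cap B$. Let $e = \nu(X_0)$ and $\nu_e = \langle \nu,e \rangle$. We choose a small coordinate cylinder around $X_0$, with axis parallel to $e$, in which $\bC$ is a graph and $\nu_e \geq \frac{1}{2}$. We shall shrink this cylinder finitely many times.

Let $b \in [b_0,1)$ and let $m$ be large. By Proposition \ref{layer}, we have $\partial_e u_m \geq c(b) \, \eps_m^{-1}$ on $\{|u_m| \leq b\}$. Moreover, for $|\lambda| \leq b$ the set $\{u_m = \lambda\}$ is the graph of a function $f_m(\cdot,\lambda)$ over a fixed ball $D \subset e^\perp$. These graphs converge to $\bC$ in $C^1$, uniformly in $\lambda$.

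The function $(\partial_e u_m)^-$ is supported in $\{|u_m| \geq b_0\}$, and it is bounded by $\eps_m^{-1}$. Kato's inequality and (\ref{exponential}) imply that it is at most $\eps_m^{10}$ in a smaller cylinder. Hence
\[h_m = \partial_e u_m + 2 \eps_m^{10}\]
is positive, and the quotient $v_m = \varphi_m/h_m$ satisfies
\begin{equation}
\label{quotient}
\text{\rm div}(h_m^2 \, \nabla v_m) = 2 \eps_m^8 \, W''(u_m) \, \varphi_m.
\end{equation}
We test (\ref{quotient}) with $\eta^2 \, v_m$. The right hand side has a favorable sign where $W''(u_m) \geq 0$, and elsewhere we have $h_m \geq c \, \eps_m^{-1}$. This gives
\begin{equation}
\label{caccioppoli}
\eps_m \int \eta^2 \, h_m^2 \, |\nabla v_m|^2 \leq C \, \eps_m \int_B \varphi_m^2 \leq C.
\end{equation}

Let $V_m(z,\lambda) = v_m(z + f_m(z,\lambda) \, e)$ for $(z,\lambda) \in D \times (-b,b)$. In these coordinates,
\begin{equation}
\label{weight}
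\eps_m \, h_m^2 \, dX = (1+o(1)) \, \sqrt{2W(\lambda)} \, \nu_e \, dz \, d\lambda.
\end{equation}
Moreover, $|\nabla_z V_m| \leq C \, |\nabla v_m|$ and $|\partial_\lambda V_m| \leq C(b) \, \eps_m \, |\nabla v_m|$. By (\ref{caccioppoli}), a subsequence of $V_m$ converges weakly in $H^1$ and strongly in $L^2$ to a function $V$ of $z$ alone. A diagonal argument makes $V$ independent of $b$. We regard $V$ as a function on $\bC$.

Let $\zeta$ be a smooth function which has compact support in the cylinder and satisfies $\partial_\nu \zeta = 0$ on $\bC$. By (\ref{quotient}),
\[\eps_m \int h_m^2 \, \langle \nabla v_m,\nabla \zeta \rangle \to 0.\]
By (\ref{caccioppoli}) and Lemma \ref{tail}, the contribution of $\{|u_m| \geq b\}$ is at most $C \, (1-b^2)^{\frac{1}{4}} + o(1)$. On $\{|u_m| \leq b\}$, the component of $\nabla \zeta$ normal to the level sets tends to zero uniformly. The tangential component of $\nabla v_m$ is a linear function of $\nabla_z V_m$ whose coefficients converge uniformly. Since the area element of $\bC$ is $\nu_e^{-1} \, dz$, it follows from (\ref{weight}) that the contribution of $\{|u_m| \leq b\}$ converges to
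\[\bigg ( \int_{-b}^b \sqrt{2W} \bigg ) \int_{\bC} \nu_e^2 \, \langle \nabla V,\nabla \zeta \rangle.\]
Letting $b \to 1$, we conclude that $\text{\rm div}_{\bC}(\nu_e^2 \, \nabla V) = 0$. As $\nu_e$ is a Jacobi field, so is $\psi = \nu_e \, V$.

Finally, (\ref{strong}) holds on $\{|u_m| \leq b\}$ because $V_m \to V$ in $L^2$. The contribution of $\{|u_m| \geq b\}$ is small by Lemma \ref{tail}. The property (\ref{strong}) determines $\psi$, so the local limits agree on overlaps. \\

Let $\mathfrak{m}$ be the span of the following Killing fields of $\R^N$: the translations in $x$; the rotations mixing a coordinate of $x'$ with a coordinate of $x''$; and the rotations mixing a coordinate of $x$ with a coordinate of $y$. This space is a complement to the Lie algebra of the isometries preserving $\bC$. Since the flow of $K_a$ preserves $\bC$ and $\nu$, we have
\begin{equation}
\label{bracket}
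K_a \langle Z,\nu \rangle = \langle [K_a,Z],\nu \rangle
\end{equation}
for every vector field $Z$. In the following, $\kappa > 0$ is the constant in Proposition \ref{expansion}.

\begin{proposition}
\label{improvement}
Suppose that each $u_m$ is stable, and that
\[\eps_m \int_{B_{3/4}} S(u_m) \leq \delta_m^2\]
for some numbers $\delta_m > 0$. After passing to a subsequence, there exists $Z \in \mathfrak{m}$ such that
\[\limsup_{m \to \infty} \, \frac{\eps_m}{\delta_m^2} \int_{B_\rho} \sum_a \big ( K_a u_m - \delta_m \, [K_a,Z] u_m \big )^2 \leq (2\rho)^{N+1+2\kappa}\]
for all $\rho \in (0,\frac{1}{2}]$.
\end{proposition}

\textbf{Proof.}
We apply Proposition \ref{compactness} to the functions $\varphi_{m,a} = \delta_m^{-1} \, K_a u_m$, and denote the limits by $\psi_a$. By Proposition \ref{hardy},
\begin{equation}
\label{no.concentration}
\eps_m \int_{B_{2/3}} |x|^{-2} \sum_a \varphi_{m,a}^2 \leq C.
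\end{equation}
Hence $\int_{\bC \cap B_{2/3}} |x|^{-2} \, \psi_a^2 < \infty$ and $\sigma \int_{\bC \cap B_{1/2}} \sum_a \psi_a^2 \leq 1$. Furthermore, (\ref{no.concentration}) shows that a thin neighborhood of the axis contributes arbitrarily little to $\eps_m \int_{B_{1/2}} \varphi_{m,a}^2$. Combining this with (\ref{strong}) and the proof of Corollary \ref{vector.fields}, we obtain
\begin{equation}
\label{norms}
\eps_m \int_{B_\rho} (\varphi_{m,a} - Y u_m)^2 \to \sigma \int_{\bC \cap B_\rho} (\psi_a - \langle Y,\nu \rangle)^2
\end{equation}
for every smooth vector field $Y$ and every $\rho \leq \frac{1}{2}$.

Write $[K_a,K_b] = \sum_c c_{ab}^c \, K_c$, and choose $\chi \in C_c^\infty(-1,1)$ with $\int \chi = 1$. Applying the commutation relation to $\Theta(u_m)$, where $\Theta' = \chi$, gives
\[K_a(\chi(u_m) \, \varphi_{m,b}) - K_b(\chi(u_m) \, \varphi_{m,a}) = \sum_c c_{ab}^c \, \chi(u_m) \, \varphi_{m,c}.\]
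The support of $\chi(u_m)$ has locally volume $O(\eps_m)$. So (\ref{strong}) and the coarea formula imply that $\chi(u_m) \, \varphi_{m,a} \, dX \to \psi_a \, \mathcal{H}^{N-1}|_{\bC}$ as distributions away from the axis. The fields $K_a$ are divergence-free, both on $\R^N$ and on $\bC$. Consequently,
\begin{equation}
\label{cocycle}
K_a \psi_b - K_b \psi_a = \sum_c c_{ab}^c \, \psi_c.
\end{equation}

Let $\mathscr{J}$ be the finite-dimensional space in Proposition \ref{expansion}, and let $\psi_a^0$ be the orthogonal projection of $\psi_a$ to $\mathscr{J}$ in $L^2(\bC \cap B_{1/2})$. This projection commutes with $G$, so the functions $\psi_a^0$ also satisfy (\ref{cocycle}). In other words, they form a cocycle of $\mathfrak{g}$ with values in $\mathscr{J}$. By Whitehead's first lemma, every cocycle of a semisimple Lie algebra with values in a finite-dimensional module is a coboundary. Thus $\psi_a^0 = K_a \xi$ for some $\xi \in \mathscr{J}$.

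By Proposition \ref{expansion}(i), $\xi$ is the sum of a $G$-invariant function and a function $\langle Z,\nu \rangle$ with $Z \in \mathfrak{m}$. Using (\ref{bracket}), we obtain $\psi_a^0 = \langle [K_a,Z],\nu \rangle$. The assertion now follows from (\ref{norms}) with $Y = [K_a,Z]$ and Proposition \ref{expansion}(ii). \\

\section{Proof of Theorem \ref{main.theorem}}

\label{proof.of.main}

Consider the manifold of all cylinders $\bC' = T(\bC)$, where $T$ is a rigid motion. For such a cylinder, we define
\[S_{\bC'}(v) = \sum_a ((T_* K_a) v)^2.\]
An isometry preserving $\bC$ acts on $x$ by an element of $O(p+1) \times O(q+1)$, possibly composed with the exchange of $x'$ and $x''$ if $p=q$. Hence $S_{\bC'}$ does not depend on the choice of $T$.

Let $\exp(Z)$ be the time-one flow of $Z \in \mathfrak{m}$. The map $Z \mapsto \exp(Z)(\bC)$ is a chart near $\bC$, and
\begin{equation}
\label{adjoint}
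\exp(Z)_* K_a = K_a + [K_a,Z] + O(|Z|^2).
\end{equation}
By (\ref{bracket}) and Proposition \ref{expansion}(i), we have
\begin{equation}
\label{transversality}
\sum_a \int_{\bC \cap B_1} \langle [K_a,Z],\nu \rangle^2 \geq c \, |Z|^2 \qquad \text{for $Z \in \mathfrak{m}$.}
\end{equation}
So we can fix a compact neighborhood $\mathscr{N}$ of $\bC$ in which $\bC$ is the only cylinder whose fields $T_* K_a$ are all tangent to $\bC \cap B_1$.

Now let $u$ be as in Theorem \ref{main.theorem}. We can choose $Q_R \in O(N)$ so that the functions $v_R(X) = u(R \, Q_R X)$ form an approximating sequence, with $\eps = R^{-1}$, along any sequence $R \to \infty$. Since $\bC$ is a cone,
\begin{equation}
\label{slow.rotation}
Q_{R'}^{-1} \, Q_R(\bC) \to \bC \qquad \text{if $R \to \infty$ and $|\log(R'/R)|$ is bounded.}
\end{equation}
We define
\[A(R)^2 = \min_{\bC' \in \mathscr{N}} \frac{1}{R} \int_{B_1} S_{\bC'}(v_R),\]
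and we denote by $\bC_R$ a cylinder at which the minimum is attained. By Corollary \ref{vector.fields} and the choice of $\mathscr{N}$,
\begin{equation}
\label{A.to.zero}
A(R) \to 0 \quad \text{and} \quad \bC_R \to \bC \qquad \text{as $R \to \infty$.}
\end{equation}

\begin{lemma}
\label{iteration}
Fix $\tau \in (0,\frac{1}{4})$ so that $4^{N+1+2\kappa} \, \tau^{2\kappa} < \frac{1}{4}$. Then $A(\tau R) \leq \frac{1}{2} \, A(R)$ for all sufficiently large $R$.
\end{lemma}

\textbf{Proof.}
Suppose that the inequality fails along a sequence $R_m \to \infty$. Put $\eps_m = R_m^{-1}$ and $\delta_m = A(R_m)$. Let $\bC_m'$ be any sequence of cylinders converging to $\bC$. By (\ref{slow.rotation}), the cylinder $\tau^{-1} \, Q_{\tau R_m}^{-1} Q_{R_m}(\bC_m')$ lies in $\mathscr{N}$ for large $m$. A change of variables therefore gives
\begin{equation}
\label{competitor}
A(\tau R_m)^2 \leq \tau^{-N-1} \, \eps_m \int_{B_\tau} S_{\bC_m'}(v_{R_m}).
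\end{equation}
The choice $\bC_m' = \bC_{R_m}$ shows that $\delta_m > 0$ for large $m$.

By (\ref{A.to.zero}), we can write $\bC_{R_m} = T_m(\bC)$ with $T_m \to \text{\rm id}$. The functions $u_m = v_{R_m} \circ T_m$ form a stable approximating sequence, and $\eps_m \int_{B_{3/4}} S(u_m) \leq \delta_m^2$. Let $Z$ be given by Proposition \ref{improvement}, and choose
\[\bC_m' = T_m \circ \exp(-\delta_m Z)(\bC).\]
Since $\delta_m \to 0$, the quadratic error in (\ref{adjoint}) is negligible. Using (\ref{competitor}) and Proposition \ref{improvement} with $\rho = 2\tau$, we obtain
\[\limsup_{m \to \infty} \frac{A(\tau R_m)^2}{A(R_m)^2} \leq \tau^{-N-1} \, (4\tau)^{N+1+2\kappa} < \frac{1}{4}.\]
This is a contradiction. \\

\begin{proposition}
\label{symmetry}
After a rigid motion and possibly a change of sign, $u$ satisfies statements (i) and (ii) of Theorem \ref{main.theorem}.
\end{proposition}

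\textbf{Proof.}
If $R$ is large, then $A(R) \leq 2^{-j} \, A(\tau^{-j} R)$ for every $j$. In view of (\ref{A.to.zero}), this means that $A(R) = 0$. Since $u$ is real analytic, it is invariant under the copy of $G$ associated with the cylinder $\bC_R^* = R \, Q_R(\bC_R)$.

We claim that $\bC_R^* = \bC_{R'}^*$ if $R$ is large and $R' \in [R,2R]$. Suppose that this fails for sequences $R_m \to \infty$ and $R_m'$, and define $u_m$ as in the proof of Lemma \ref{iteration}. In the coordinates of $u_m$, the two cylinders are $\bC$ and $\exp(Z_m)(\bC)$, where $Z_m \in \mathfrak{m} \setminus \{0\}$ and $Z_m \to 0$. We may assume that $Z_m/|Z_m| \to Z$. The vector fields $|Z_m|^{-1} \, (\exp(Z_m)_* K_a - K_a)$ annihilate $u_m$ and converge to $[K_a,Z]$. By Corollary \ref{vector.fields}, we have $\langle [K_a,Z],\nu \rangle = 0$ for all $a$. This contradicts (\ref{transversality}).

Thus $\bC_R^*$ is eventually independent of $R$, and we may move it to $\bC$. The orbits of $G$ are the level sets of $(s,t,y)$, which proves (i). Blow-downs do not depend on the choice of the origin. So (\ref{A.to.zero}) shows that $\bC$ is the only blow-down. By Proposition \ref{layer}(i) and continuity in $R$, the signs on the two sides of $\bC$ are opposite and eventually constant. This proves (ii). \\

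\begin{proposition}
\label{monotonicity}
We have $\partial_s u > 0$ for $s > 0$ and $\partial_t u < 0$ for $t > 0$.
\end{proposition}

\textbf{Proof.}
Let $\Psi = \nabla_{x'} u = (\partial_s u) \, x'/s$ on the open set $\{\langle x',\nabla_{x'} u \rangle < 0\}$, and let $\Psi = 0$ elsewhere. The function $\nabla_{x'} u$ vanishes on the boundary of this set, so Lemma \ref{kato} applies. Put $I(R) = \int_{B_R} |\Psi|^2$, and let $\theta \in (0,1)$.

Since $|\nabla(x'/s)|^2 = p/s^2$, the inequality (\ref{gain}) gives
\[\int_{B_R \cap \{|x| \leq \theta R\}} |\Psi|^2 \leq C \, \theta^2 \, I(2R).\]
If $R$ is large depending on $\theta$, Proposition \ref{layer} shows that $\partial_s u > 0$ on $B_{2R} \cap \{|x| \geq \frac{1}{2} \theta R\} \cap \{|u| \leq b_0\}$. Hence $W''(u) \geq 1$ at all points of $B_{2R} \cap \{|x| \geq \frac{1}{2} \theta R\}$ where $\Psi \neq 0$. By (\ref{tested}),
\[\int_{B_R \cap \{|x| \geq \theta R\}} |\Psi|^2 \leq C \, (\theta R)^{-2} \, I(2R).\]
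Choosing $\theta$ small, we obtain $I(R) \leq 2^{-N-1} \, I(2R)$ for all large $R$. Since $I(R) \leq C \, R^N$, this forces $\Psi = 0$.

Thus $\partial_s u \geq 0$. The strict inequality follows from the strong maximum principle for $\partial_1 u$ on the half-space $\{x_1 > 0\}$. The argument for $\partial_t u$ is the same. This completes the proof of Theorem \ref{main.theorem}. \\

\section{Proof of Theorem \ref{monotone.theorem}}

\label{one.blow.down}

\begin{lemma}
\label{isolation}
Let $\mathscr{B}$ be a family of stationary integral $(n-1)$-dimensional cones in $\R^n$ which is connected with respect to weak convergence of the area measures. If $C_{p,q} \in \mathscr{B}$, then $\mathscr{B}$ consists of rotated copies of $C_{p,q}$.
\end{lemma}

\textbf{Proof.}
The rotated copies form a closed subset of $\mathscr{B}$, so it suffices to show that this subset is open. Let $\Sigma$ be the link of $C_{p,q}$. By Allard's theorem \cite{Allard}, the link of a nearby cone is the graph over $\Sigma$ of a function $f$ with small $C^{2,\alpha}$ norm. The kernel of the Jacobi operator of $\Sigma$ is generated by rotations; see the proof of Proposition \ref{expansion}. After a rotation, we may therefore assume that $f$ is orthogonal to this kernel. The minimal surface equation then gives $\|f\|_{C^{2,\alpha}} \leq C \, \|f\|_{C^{2,\alpha}}^2$, hence $f = 0$. \\

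Suppose that a solution $u$ has a blow-down. By Modica's monotonicity formula \cite{Modica3}, the numbers $\mu_R(B_1)$ increase to a finite limit. By \cite{HT}, the family $\{\mu_R\}_{R \geq 1}$ is precompact, and each limit as $R \to \infty$ is the area measure of a stationary integral varifold. This varifold has constant density ratios at the origin, so it is a cone. Since $\mu_R$ depends continuously on $R$, the set of all limits is connected.

If $k=0$, Lemma \ref{isolation} now shows that the hypothesis of Theorem \ref{main.theorem} is satisfied. This proves the first statement in Theorem \ref{ordering.theorem}.

Next, let $u$ be as in Theorem \ref{monotone.theorem}. By \cite{AAC}, $u$ is a minimizer. Hence each limit of $\mu_R$ is the area measure of the boundary of a perimeter-minimizing cone $E$, which is a limit of the sets $\{u_R > 0\}$ (see \cite{Modica1}). This cone is not a half-space, since its density equals that of $C_{p,q}$. Moreover, $E + \lambda \, e_{n+1} \subset E$ for all $\lambda > 0$. By De Giorgi's theorem (see \cite{Giusti}, Chapter 17), a minimizing cone with these two properties is a vertical cylinder.

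Applying Lemma \ref{isolation} to the cross-sections, we see that every limit is a vertical cylinder over a rotated copy of $C_{p,q}$. Thus Theorem \ref{main.theorem} applies, and the axis of symmetry is vertical. This proves Theorem \ref{monotone.theorem}.

\section{Proof of Theorem \ref{ordering.theorem}}

\label{ordering}

Let $k=0$, and let $u_1$ and $u_2$ be minimizers in standard position. The difference $D = u_1 - u_2$ satisfies
\[\Delta D = P \, D, \qquad P = \int_0^1 W''(u_2 + \lambda D) \, d\lambda.\]
By the strong maximum principle, it suffices to show that $D$ does not change sign. Suppose that it does. Then the distribution
\[\mu = \Delta D^+ - P \, D^+ = \Delta D^- - P \, D^-\]
is nonzero, again by the strong maximum principle.

\begin{lemma}
\label{cut.and.paste}
For $R \geq 1$, $\zeta \in C_c^\infty(B_R)$, and either choice of sign,
\[\mu(\zeta)^2 \leq C \, \|\zeta\|_{H^1}^2 \int_{B_{R+3} \setminus B_R} (D^\pm)^2.\]
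\end{lemma}

\textbf{Proof.}
By symmetry, we may consider $D^+$. We replace $W(\lambda)$ by $(|\lambda|-1)^2$ for $|\lambda| \geq 1$. Then $W''$ is bounded, and a truncation argument shows that $u_1$ and $u_2$ remain minimizers. Let $\mathscr{E}$ denote the energy on $B_{R+3}$.

Choose a cutoff function $\eta$ with $\eta = 1$ on $B_{R+1}$ and $\eta = 0$ outside $B_{R+2}$. Put $\tilde{u}_1 = u_1 - \eta D^+$ and $\tilde{u}_2 = u_2 + \eta D^+$. The sum of the two energy densities is unchanged on $B_{R+1}$ and outside $B_{R+2}$. In between, it changes by at most $C \, (|\nabla D^+|^2 + (D^+)^2)$. Using Caccioppoli's inequality for $D^+$ and the minimality of $u_2$, we obtain
\[\mathscr{E}(\tilde{u}_1) \leq \mathscr{E}(u_1) + C \int_{B_{R+3} \setminus B_R} (D^+)^2.\]
On $B_R$, we have $\tilde{u}_1 = u_1 - D^+$ and $W'(\tilde{u}_1) = W'(u_1) - P \, D^+$. Thus, the minimality of $u_1$ gives
\[\mathscr{E}(u_1) \leq \mathscr{E}(\tilde{u}_1 + \lambda \zeta) \leq \mathscr{E}(\tilde{u}_1) + \lambda \, \mu(\zeta) + C \, \lambda^2 \, \|\zeta\|_{H^1}^2\]
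for all $\lambda \in \R$. It remains to optimize over $\lambda$. \\

Since $\mu \neq 0$, there is a constant $c > 0$ such that
\begin{equation}
\label{lower.bound}
\int_{B_{R+3} \setminus B_R} (D^\pm)^2 \geq c \qquad \text{for all large $R$.}
\end{equation}

Let $\Omega_j = \{|u_j| \leq b_0\}$. If $|X_m| \to \infty$, then Proposition \ref{layer} shows that a subsequence of $u_j(X_m + \cdot)$ converges to $\pm 1$ or to $g(\xi + a_j)$. In the second case, $X_m/|X_m|$ converges to a point of $C_{p,q}$, and $\xi$ is the coordinate in the direction of the normal $\nu$ at that point. We write $z$ for the coordinate in the direction of $\lim X_m/|X_m|$.

We shall often view $G$-invariant functions as functions on the quadrant of pairs $(s,t)$. By Theorem \ref{main.theorem}(iii), $u_j$ is strictly decreasing in the polar angle. Hence each large quarter circle meets $\Omega_j$ in a single arc of bounded length, which contains exactly one zero of $u_j$. These zeros form a curve whose tangent converges to the direction of $C_{p,q}$.

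\begin{proposition}
\label{no.zeros}
The zeros of $D$ in $\Omega_1 \cup \Omega_2$ form a bounded set.
\end{proposition}

\textbf{Proof.}
Suppose that $D(X_m) = 0$, where $X_m \in \Omega_1 \cap \Omega_2$ and $R_m = |X_m| \to \infty$. Let
\[M_m = \max_{X \in \R^n} |D(X)| \, e^{-\frac{1}{10} \, ||X| - R_m|},\]
and let $Y_m$ be a point where the maximum is attained. By (\ref{lower.bound}), we have $M_m \geq c \, R_m^{-\frac{n-1}{2}}$. Since $|D| \leq 2$, it follows that $||Y_m| - R_m| \leq C \log R_m$. In particular, $|Y_m| \to \infty$.

\textit{Step 1:} We claim that $|Y_m| - R_m$ is bounded. If not, then a subsequence of $D(Y_m + \cdot)/|D(Y_m)|$ converges to a function $\varphi$ such that $|\varphi(0)| = 1$ and $|\varphi| \leq e^{\pm z/10}$, for one fixed choice of sign. Let $\bar{u}_j$ be the limit of $u_j(Y_m + \cdot)$. There are three cases.
\begin{itemize}
\item If $\bar{u}_1 \neq \bar{u}_2$, then $\varphi$ is a multiple of $\bar{u}_1 - \bar{u}_2$, and so is independent of $z$.
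\item If $\bar{u}_1 = \bar{u}_2 = \pm 1$, then $\Delta \varphi = 2\varphi$, and (\ref{exponential}) applies on arbitrarily large balls.
\item If $\bar{u}_1 = \bar{u}_2 = g(\xi+a)$, then $\varphi$ depends only on $z$ and $\xi$ by symmetry, and $\varphi = (\alpha + \beta z) \, g'(\xi+a)$ by Proposition \ref{planar.liouville}.
\end{itemize}
In each case, the bound $|\varphi| \leq e^{\pm z/10}$ forces $\varphi = 0$. This proves the claim.

\textit{Step 2:} Fix $L \geq 4$. Let $X$ be a point of the quadrant with $||X| - R_m| \leq L$, and let $d = |X - X_m|$. We claim that
\begin{equation}
\label{transverse.decay}
|D(X)| \leq C(L) \, M_m \, e^{-\frac{d}{10}}.
\end{equation}
By the description of $\Omega_j$ given above, a point $X' \in \Omega_j$ with $||X'| - R_m| \leq \frac{1}{2} R_m$ satisfies $|X' - X_m| \leq C + 2 \, ||X'| - R_m|$. If $d$ is large depending on $L$, then the ball $B_{d/4}(X)$ is therefore disjoint from $\Omega_1 \cup \Omega_2$, and $u_1$ and $u_2$ have the same sign on it. So $P \geq 1$ on this ball, and (\ref{exponential}) gives
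\[|D(X)| \leq C \, e^{-\frac{d}{8}} \, M_m \, e^{\frac{1}{10} \, (L + \frac{d}{4})}.\]
This proves (\ref{transverse.decay}).

\textit{Step 3:} Since $u_1(X_m) = u_2(X_m)$, the functions $u_1(X_m + \cdot)$ and $u_2(X_m + \cdot)$ have the same limit $g(\xi+a)$ along a subsequence. By Proposition \ref{planar.liouville} and the equation $D(X_m) = 0$, we may assume that
\[M_m^{-1} \, D(X_m + \cdot) \to \beta \, z \, g'(\xi+a).\]
By Steps 1 and 2, the distance from $Y_m$ to $X_m$ in the quadrant is bounded. Hence $\beta \neq 0$. After exchanging $u_1$ and $u_2$, we may assume that $\beta > 0$.

The volume element of $\R^n$ is a constant multiple of $s^p \, t^q \, ds \, dt$, and $p+q = n-2$. By (\ref{transverse.decay}) and dominated convergence,
\[\int_{B_{R_m+4} \setminus B_{R_m+1}} (D^-)^2 = o(M_m^2 \, R_m^{n-2}).\]
Let $\zeta \geq 0$ be a smooth function on $\R^2$ which is supported in $B_{1/2}$ and positive at the origin. Let $\zeta_m$ be the $G$-invariant function given by $\zeta(\cdot - X_m)$ on the quadrant. Then $\|\zeta_m\|_{H^1}^2 \leq C \, R_m^{n-2}$, and
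\[\frac{\mu(\zeta_m)}{M_m \, R_m^{n-2}} = \frac{\int D^- \, (\Delta \zeta_m - P \, \zeta_m)}{M_m \, R_m^{n-2}} \to c \, \beta \int_{\R} \zeta(0,\xi) \, g'(\xi+a) \, d\xi > 0,\]
where $\zeta$ is written in the coordinates $(z,\xi)$. These three relations contradict Lemma \ref{cut.and.paste} with $R = R_m+1$. \\

We can now finish the proof of Theorem \ref{ordering.theorem}. By Proposition \ref{no.zeros}, the nodal curves of $u_1$ and $u_2$ are disjoint outside a large ball $B$. After exchanging the indices, we may assume that $\{u_2 \geq 0\} \setminus B \subset \{u_1 > 0\}$. Then $D > 0$ on both curves. Since $\Omega_j \setminus B$ is connected, we have $D > 0$ on $(\Omega_1 \cup \Omega_2) \setminus B$.

At a point outside $B$ where $D < 0$, the numbers $u_1$ and $u_2$ therefore have the same sign and absolute value greater than $b_0$. Consequently, $\Delta D^- \geq D^-$ outside $B$. By (\ref{exponential}), $D^-$ decays exponentially. This contradicts (\ref{lower.bound}), and Theorem \ref{ordering.theorem} is proved.

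To deduce Corollary \ref{simons}, we put $u$ in standard position and compare it with the minimizer $\tilde{u}(x',x'') = -u(x'',x')$, which is also in standard position. If $u \neq \tilde{u}$, then $u - \tilde{u}$ has no zeros, and on the cone this function equals $2u$. If $u = \tilde{u}$, then $u$ vanishes on the cone and has the sign of $s-t$ by Proposition \ref{monotonicity}. By \cite{Cabre}, $u$ is the saddle solution in this case.

\appendix

\section{The spectra of some linearized operators}

We record two standard computations.

\begin{proposition}
\label{expansion}
There exist a constant $\kappa > 0$ and a finite-dimensional $G$-invariant space $\mathscr{J}$ of Jacobi fields, contained in $L_{loc}^2(\bC)$, with the following properties:
\begin{itemize}
\item[(i)] The map $Z \mapsto \langle Z,\nu \rangle$ is injective on $\mathfrak{m}$. The space $\mathscr{J}$ is the direct sum of its image and the subspace of $G$-invariant functions in $\mathscr{J}$.
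\item[(ii)] Let $\psi$ be a Jacobi field with $\int_{\bC \cap B_{2/3}} |x|^{-2} \, \psi^2 < \infty$, and let $\psi^0$ be its orthogonal projection to $\mathscr{J}$ in $L^2(\bC \cap B_{1/2})$. Then
\[\int_{\bC \cap B_\rho} (\psi - \psi^0)^2 \leq (2\rho)^{N+1+2\kappa} \int_{\bC \cap B_{1/2}} \psi^2 \qquad \text{for $0 < \rho \leq \tfrac{1}{2}$.}\]
\end{itemize}
\end{proposition}

\textbf{Proof.}
The link of $C_{p,q}$ is $\Sigma = S^p(\sqrt{p/(p+q)}) \times S^q(\sqrt{q/(p+q)})$, and $|A_\Sigma|^2 = p+q$. Products $F$ of spherical harmonics of degrees $i$ and $j$ are eigenfunctions of $-\Delta_\Sigma$ with eigenvalue
\[\lambda_{ij} = (p+q) \, \Big ( \frac{i(i+p-1)}{p} + \frac{j(j+q-1)}{q} \Big ).\]
Let $a_{ij}$ be the larger root of $a \, (a+p+q-1) = \lambda_{ij} - (p+q)$. Since $p+q \geq 6$, the roots are real and distinct; that is, the cone is strictly stable. We have $a_{10} = a_{01} = 0$ and $a_{11} = 1$, while $a_{ij} > 1$ if $i \geq 2$ or $j \geq 2$. The kernel of the Jacobi operator of $\Sigma$ corresponds to $(i,j) = (1,1)$.

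We use the following result of Simon \cite{Simon2}; see also \cite{ES}, Section 2. A Jacobi field as in (ii) is a sum, convergent in $L^2(\bC \cap B_{1/2})$, of Jacobi fields of the form
\[|x|^{a_{ij}} \, F \Big ( \frac{x}{|x|} \Big ) \, h(|x|^2,y),\]
where $h(|x|^2,y)$ is a homogeneous polynomial in $(x,y)$. Terms of different total degree are orthogonal on every ball centered at the origin.

Let $\mathscr{J}$ be the span of the terms of total degree at most $1$. The degrees form a discrete set, so the remaining terms have degree at least $1+\kappa$ for some $\kappa > 0$. As $\bC$ has dimension $N-1$, statement (ii) follows.

The terms with $(i,j) = (0,0)$ are $G$-invariant. The other terms in $\mathscr{J}$ are spanned by the functions $x_l/|x|$, $y_\alpha \, x_l/|x|$, and $x_l' \, x_{l'}''/|x|$. Since $\nu$ is a constant multiple of $(q \, x',-p \, x'',0)/|x|$, these are, up to nonzero factors, the normal components of the generators of $\mathfrak{m}$. This proves (i). \\

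\begin{proposition}
\label{planar.liouville}
Let $\varphi(z,\xi)$ be a solution of $\Delta \varphi = W''(g(\xi)) \, \varphi$ on $\R^2$ with $|\varphi| \leq C \, e^{|z|/10}$. Then $\varphi = (\alpha + \beta z) \, g'(\xi)$ for some constants $\alpha$ and $\beta$.
\end{proposition}

\textbf{Proof.}
By (\ref{exponential}) and interior estimates, $\varphi$ and its derivatives are bounded by $C \, e^{|z|/10 - c|\xi|}$. We have $W''(g(\xi)) = 2 - 3 \, \text{\rm sech}^2(\xi/\sqrt{2})$. The operator $-\partial_\xi^2 + W''(g)$ has kernel spanned by $g'$, and the rest of its spectrum lies in $[\frac{3}{2},\infty)$. Hence the coefficient of $g'$ in $\varphi(z,\cdot)$ is an affine function of $z$. The squared $L^2$ norm $f(z)$ of the orthogonal part satisfies $f'' \geq 3f$ and $f \leq C \, e^{|z|/5}$. Thus $f = 0$.

\begin{thebibliography}{99}

\bibitem{AAC} G.~Alberti, L.~Ambrosio, and X.~Cabr\'e, \textit{On a long-standing conjecture of E.~De Giorgi: symmetry in 3D for general nonlinearities and a local minimality property,} Acta Appl. Math. 65 (2001)

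\bibitem{Allard} W.~Allard, \textit{On the first variation of a varifold,} Ann. of Math. 95 (1972)

\bibitem{AC} L.~Ambrosio and X.~Cabr\'e, \textit{Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi,} J. Amer. Math. Soc. 13 (2000)

\bibitem{BCN} H.~Berestycki, L.~Caffarelli, and L.~Nirenberg, \textit{Further qualitative properties for elliptic equations in unbounded domains,} Ann. Scuola Norm. Sup. Pisa 25 (1997)

\bibitem{BDG} E.~Bombieri, E.~De Giorgi, and E.~Giusti, \textit{Minimal cones and the Bernstein problem,} Invent. Math. 7 (1969)

\bibitem{Brendle1} S.~Brendle, \textit{Rotational symmetry of self-similar solutions to the Ricci flow,} Invent. Math. 194 (2013)

\bibitem{Brendle2} S.~Brendle, \textit{Ancient solutions to the Ricci flow in dimension $3$,} Acta Math. 225 (2020)

\bibitem{BC} S.~Brendle and K.~Choi, \textit{Uniqueness of convex ancient solutions to mean curvature flow in $\R^3$,} Invent. Math. 217 (2019)\bibitem{Cabre} X.~Cabr\'e, \textit{Uniqueness and stability of saddle-shaped solutions to the Allen-Cahn equation,} J. Math. Pures Appl. 98 (2012)

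\bibitem{CT} X.~Cabr\'e and J.~Terra, \textit{Saddle-shaped solutions of bistable diffusion equations in all of $\R^{2m}$,} J. Eur. Math. Soc. 11 (2009)

\bibitem{CM} O.~Chodosh and C.~Mantoulidis, \textit{Minimal surfaces and the Allen-Cahn equation on $3$-manifolds: index, multiplicity, and curvature estimates,} Ann. of Math. 191 (2020)

\bibitem{dPKW} M.~del Pino, M.~Kowalczyk, and J.~Wei, \textit{On De Giorgi's conjecture in dimension $N \geq 9$,} Ann. of Math. 174 (2011)

\bibitem{ES} N.~Edelen and G.~Sz\'ekelyhidi, \textit{A Liouville-type theorem for cylindrical cones,} arXiv:2301.05967

\bibitem{GG} N.~Ghoussoub and C.~Gui, \textit{On a conjecture of De Giorgi and some related problems,} Math. Ann. 311 (1998)

\bibitem{Giusti} E.~Giusti, \textit{Minimal surfaces and functions of bounded variation,} Birkh\"auser (1984)

\bibitem{HT} J.~Hutchinson and Y.~Tonegawa, \textit{Convergence of phase interfaces in the van der Waals-Cahn-Hilliard theory,} Calc. Var. PDE 10 (2000)

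\bibitem{LS} S.~Lee and L.~Sarnataro, \textit{A uniqueness theorem for Allen-Cahn global minimizers asymptotic to the Simons cone,} arXiv:2611.13435

\bibitem{LWW} Y.~Liu, K.~Wang, and J.~Wei, \textit{Global minimizers of the Allen-Cahn equation in dimension $n \geq 8$,} J. Math. Pures Appl. 108 (2017)

\bibitem{Mazet} L.~Mazet, \textit{Minimal hypersurfaces asymptotic to Simons cones,} arXiv:1407.2474

\bibitem{Modica1} L.~Modica, \textit{$\Gamma$-convergence to minimal surfaces problem and global solutions of $\Delta u = 2(u^3-u)$,} in: Recent methods in nonlinear analysis, Pitagora (1979)

\bibitem{Modica2} L.~Modica, \textit{A gradient bound and a Liouville theorem for nonlinear Poisson equations,} Comm. Pure Appl. Math. 38 (1985)

\bibitem{Modica3} L.~Modica, \textit{Monotonicity of the energy for entire solutions of semilinear elliptic equations,} in: Partial differential equations and the calculus of variations II, Birkh\"auser (1989)

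\bibitem{Moser} J.~Moser, \textit{Minimal solutions of variational problems on a torus,} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 3 (1986)

\bibitem{OpenAI} OpenAI, \textit{A positive resolution of De Giorgi's conjecture in dimension eight,} preprint (2026), github.com/openai/math

\bibitem{PW} F.~Pacard and J.~Wei, \textit{Stable solutions of the Allen-Cahn equation in dimension $8$ and minimal cones,} J. Funct. Anal. 264 (2013)

\bibitem{Savin} O.~Savin, \textit{Regularity of flat level sets in phase transitions,} Ann. of Math. 169 (2009)

\bibitem{Simon1} L.~Simon, \textit{Uniqueness of some cylindrical tangent cones,} Comm. Anal. Geom. 2 (1994)

\bibitem{Simon2} L.~Simon, \textit{A Liouville-type theorem for stable minimal hypersurfaces,} arXiv:2101.06404

\bibitem{SS} L.~Simon and B.~Solomon, \textit{Minimal hypersurfaces asymptotic to quadratic cones in $\R^{n+1}$,} Invent. Math. 86 (1986)

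\bibitem{SZ} P.~Sternberg and K.~Zumbrun, \textit{A Poincar\'e inequality with applications to volume-constrained area-minimizing surfaces,} J. Reine Angew. Math. 503 (1998)

\bibitem{Wang} K.~Wang, \textit{A new proof of Savin's theorem on Allen-Cahn equations,} J. Eur. Math. Soc. 19 (2017)

\end{thebibliography}

\end{document}
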